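\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Critical Sum of Greatest Common Divisors]
{The Order of Magnitude of the Critical Sum of Greatest Common Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The maximal size of $\frac1N\sum\gcd(m,n)/\sqrt{mn}$, summed over the pairs from a set of $N$
integers, is a classical problem in which only the asymptotic behavior of the logarithm has been known.
We determine this maximum up to a constant factor, and we do the same for the largest eigenvalue of the
associated matrices. Both are expressed through a Chernoff-type bound built from an Euler product.
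Their ratio has exact order $\sqrt{\log N\log\log N/\log\log\log N}$.
We also find the second term in the expansion of their logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Draw $X_{1},\ldots,X_{n}$ independently and uniformly from $\{1,\ldots,n\}$, and let $\rho_{n}(\ell)$ be the
proportion of pairs $(i,j)$ with $\gcd(X_{i},X_{j})=\ell$. A classical theorem says that
\begin{equation}\label{LLN}
\rho_{n}(\ell)\rightarrow\frac{6}{\pi^{2}\ell^{2}}
\end{equation}
in probability. The fluctuations are Gaussian, see Fern\'{a}ndez and Fern\'{a}ndez \cite{FF}, and Mehrdad and Zhu \cite{MZ}
proved a large deviation principle. Their rate function balances a quadratic functional against an entropy,
on a space with one coordinate for each prime.

These results say how unlikely it is that the greatest common divisors in a sample are atypical. One can also ask how
atypical they can be at all, when the integers are only required to be distinct. For a single $\ell$ the answer is trivial.
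It is far from trivial for the first moment $\sum_{\ell}\ell\rho_{n}(\ell)$, which just fails to converge under the limit law \eqref{LLN}.
After a normalization that makes it invariant under dilations, this moment leads to
\begin{equation}
K(m,n):=\frac{\gcd(m,n)}{\sqrt{mn}},
\qquad
\Gamma(N):=\sup_{|A|=N}\frac{1}{N}\sum_{m,n\in A}K(m,n),
\end{equation}
where $A$ runs over sets of positive integers. We also let $\Lambda(N)$ be the supremum, over the same sets, of the largest
eigenvalue of the matrix $(K(m,n))_{m,n\in A}$. For $A=\{1,\ldots,N\}$ the normalized sum has order $\log N$, but
$\Gamma(N)$ is much larger.

The analogous problem for the kernel $K^{2\alpha}$ has a long history. For $\alpha=1$ it was a prize problem suggested by Erd\H{o}s.
G\'{a}l \cite{Gal} found the order of magnitude $(\log\log N)^{2}$, and Lewko and Radziwi{\l}{\l} \cite{LR} found the constant.
For $\frac12<\alpha<1$ see Aistleitner, Berkes and Seip \cite{ABS}, and for $\alpha<\frac12$ see Bondarenko, Hilberdink and Seip \cite{BHS}.
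Our case $\alpha=\frac12$ is the critical one. It arose in metric Diophantine approximation, in the work of Dyer and Harman \cite{DH},
and it is the case behind the known large values of the Riemann zeta function on the critical line.
Write $\log_{k}$ for the $k$th iterate of the logarithm. After \cite{DH} and \cite{ABS}, Bondarenko and Seip \cite{BS1}, \cite{BS2}
found the order of $\log\Gamma(N)$, and de la Bret\`{e}che and Tenenbaum \cite{BT} proved that
\begin{equation}\label{BT}
\Gamma(N)=\exp\left\{(2\sqrt{2}+o(1))\sqrt{\frac{\log N\log_{3}N}{\log_{2}N}}\right\}.
\end{equation}
The same holds for $\Lambda(N)$, because $\Gamma(N)\leq\Lambda(N)\ll\Gamma(N)\log N$ by Theorem 5 of \cite{ABS}.
As far as we know, \eqref{BT} is the most precise estimate available. For recent work on sets of integers without
small prime factors, see Hauke-Treuer and Munsch \cite{HM}.

The error term in \eqref{BT} hides a factor that may exceed every power of $\log N$. Our main contribution is to reduce this
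uncertainty to a bounded factor, for both $\Gamma(N)$ and $\Lambda(N)$. This is the precision of G\'{a}l's theorem.
As in \cite{MZ}, the answer comes from a competition between a quadratic functional and an entropy. A Chernoff-type bound
turns out to be of the right order for $\Lambda(N)$. For $\Gamma(N)$ there is a correction in the spirit of
Bahadur and Ranga Rao \cite{BR}, and the main difficulty is to prove that no set can avoid it.

Several ideas come from elsewhere. The product inequality in Lemma \ref{Product} is the tensorization argument of
Bonami \cite{Bonami} and Beckner \cite{Beckner}. Inequalities of this kind were used to bound eigenvalues on subsets of the discrete cube by
Samorodnitsky \cite{Sam}. Removing one prime at a time, and showing that its exponent concentrates on one value, is the method of
Koukoulopoulos and Maynard \cite{KM} as simplified by Green and Walker \cite{GW}. The first step of our Lemma \ref{Local}
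is a variant of Lemma 2.1 in \cite{GW}. An induction on the dimension that carries an auxiliary function of the sizes of the sets
appears in Bobkov \cite{Bobkov} and in De, Mossel and Neeman \cite{DMN}.

Section \ref{MainSection} contains the statements. The Euler product that appears in them is studied in Section \ref{EulerProofs}.
The upper bounds are proved in Section \ref{UpperProofs} and the lower bounds in Section \ref{LowerProofs}.

\section{Main Results}\label{MainSection}

\subsection{Order of Magnitude}

Throughout, $p$ denotes a prime, and implied constants are absolute unless a dependence is shown. We take $0<\eta\leq1$ and put
\begin{equation}
\beta:=\frac{1+\eta}{2}.
\end{equation}
A probability vector is a finitely supported probability measure $a=(a_{i})$ on $\mathbb{Z}$. For $0<\epsilon<1$, let
\begin{equation}\label{kappa}
F(a):=\sum_{i,j\in\mathbb{Z}}\epsilon^{|i-j|}(a_{i}a_{j})^{\beta},
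\qquad
\kappa_{\eta}(\epsilon):=\sup_{a}F(a).
\end{equation}
Thus $\kappa_{\eta}(\epsilon)$ is the norm of convolution with $\epsilon^{|i|}$, from $\ell^{1/\beta}(\mathbb{Z})$ to its dual. It lies
between $1$ and $\frac{1+\epsilon}{1-\epsilon}$. We define
\begin{equation}
Z_{\eta}:=\prod_{p}\kappa_{\eta}(p^{-1/2}),
\qquad
Z(N):=\inf_{0<\eta\leq1}N^{\eta}Z_{\eta},
\qquad
\eta_{N}:=\sqrt{\frac{2\log_{3}N}{\log N\log_{2}N}}.
\end{equation}
The product converges by Lemma \ref{Tail} below.

\begin{theorem}\label{MainThm}
For all sufficiently large $N$,
\begin{equation}
\Lambda(N)\asymp Z(N)
\qquad\text{and}\qquad
\Gamma(N)\asymp\eta_{N}Z(N).
\end{equation}
In particular,
\begin{equation}
\frac{\Lambda(N)}{\Gamma(N)}\asymp\sqrt{\frac{\log N\log_{2}N}{\log_{3}N}}.
\end{equation}
\end{theorem}

The upper bound for $\Gamma(N)$ is a consequence of an inequality for two sets.

\begin{theorem}\label{SetThm}
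For all $0<\eta\leq1$ and all finite sets $A,B$ of positive integers,
\begin{equation}
\sum_{m\in A}\sum_{n\in B}\frac{\gcd(m,n)}{\sqrt{mn}}\ll\eta Z_{\eta}\left(|A||B|\right)^{(1+\eta)/2}.
\end{equation}
\end{theorem}

Here is a heuristic explanation. Give each prime an independent exponent, distributed according to a maximizer in \eqref{kappa}.
This defines a law $\nu$ on the integers, with information function $I(x)=-\log\nu(x)$. The function $\nu^{\beta}$ has
energy $\sum K(x,y)\nu(x)^{\beta}\nu(y)^{\beta}=Z_{\eta}$. Now pick a pair $(x,y)$ with probability proportional to its term in this sum.
A large prime $p$ with $\log p\ll1/\eta$ contributes about $\frac{\log p}{\eta p}$ to the variance of $I(x)-I(y)$, so this difference has size $1/\eta$.
To obtain a function supported on $N$ points, we restrict $\nu^{\beta}$ to a window $\log N-W\leq I\leq\log N$.
A window of width $1/\eta$ costs only a constant factor, and this gives the value of $\Lambda(N)$.
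An indicator function, however, corresponds to a window of bounded width. The chance that $y$ stays in such a window with $x$ is about $\eta$, and this gives
the value of $\Gamma(N)$.

An arbitrary set need not resemble a window of any product measure. To prove Theorem \ref{SetThm} we add the primes one at a time,
and we follow the best bound as a function of $\log(|A|/|B|)$. This function obeys a nonlinear recursion that is close to the heat equation.
The factor $\eta$ is the height of a Gaussian whose variance has grown to $\eta^{-2}$.

\subsection{Second-Order Expansion}

The size of $Z(N)$ is governed by the function
\begin{equation}
g(s):=\sup_{a}\left\{2s\sum_{i}\sqrt{a_{i}a_{i+1}}+\sum_{i}a_{i}\log a_{i}\right\},\qquad s>0,
\end{equation}
where $a$ runs over probability vectors. It is convex, and $0\leq g(s)\leq2s$.

\begin{theorem}\label{SizeThm}
The limit
\begin{equation}
c_{*}:=\lim_{s_{0}\rightarrow0}\left\{\int_{s_{0}}^{\infty}\frac{g(s)}{s^{3}}ds-\log\left(2\log\frac{1}{s_{0}}\right)\right\}
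\end{equation}
exists and is finite, and
\begin{equation}\label{Zeta}
\log Z_{\eta}=\frac{\log(2\log(1/\eta))+c_{*}+o(1)}{\eta\log(1/\eta)}\qquad\text{as $\eta\rightarrow0$}.
\end{equation}
For large $N$ the infimum defining $Z(N)$ is attained in $[\eta_{N}/2,2\eta_{N}]$, and
\begin{equation}\label{ZN}
\log Z(N)=2\sqrt{2}\sqrt{\frac{\log N\,(\log_{3}N+c_{*}+o(1))}{\log_{2}N}}.
\end{equation}
\end{theorem}

By Theorem \ref{MainThm}, the expansion \eqref{ZN} also holds for $\log\Gamma(N)$ and $\log\Lambda(N)$.
Its first term is \eqref{BT}, which we do not use in the proofs.

\begin{remark}
Sets that come within a constant factor of $\Lambda(N)$ must involve very large primes. Suppose that no element of $A$ has a prime factor
above $z$, where $|A|=N$ and $\eta_{N}^{-10}\leq z\leq e^{c/\eta_{N}}$, with $c>0$ a small absolute constant.
The primes in $(z,z^{2}]$ may then be left out of the product in Lemma \ref{Product}. By \eqref{smalls}, the largest eigenvalue on $A$ is at most
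$Z(N)\exp(-c/(\eta_{N}\log z))$.
\end{remark}

\begin{remark}
We do not prove that $\Lambda(N)/Z(N)$ or $\Gamma(N)/(\eta_{N}Z(N))$ converges. The primes with $\log p\asymp1/\eta_{N}$ affect both ratios
by bounded factors, which our method does not evaluate.
\end{remark}

\section{Proofs of the Estimates for the Euler Product}\label{EulerProofs}

We begin with two definitions. We abbreviate $\kappa_{p}:=\kappa_{\eta}(p^{-1/2})$, and we assume throughout that $\epsilon\leq2^{-1/2}$.

\begin{definition}
For $M\in\mathbb{N}$, let $\kappa_{\eta}^{(M)}(\epsilon)$ be the maximum of $F(a)$ over the probability vectors supported on $\{1,\ldots,M\}$.
\end{definition}

\begin{definition}\label{Param}
For $\eta\leq\frac{1}{10}$ and $L\geq5$, put
\begin{gather*}
\tau:=e^{-L},\qquad\epsilon:=\tau^{1-\beta}-\tau^{\beta}=2e^{-L/2}\sinh(\eta L/2),\qquad s:=\epsilon/\eta,
\\
\xi:=\epsilon\tau^{\beta}=\tau(1-\tau^{\eta}),\qquad v:=4\xi L^{2}.
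\end{gather*}
Let $\ell(L):=-2\log\epsilon$. For a prime $p\geq e^{\ell(5)}$, let $L_{p}$ be the solution of $\ell(L)=\log p$, and let $v_{p}$ be
the corresponding value of $v$.
\end{definition}

The derivative $\ell'(L)=1-\eta\coth(\eta L/2)$ lies in $[\frac12,1]$, so $L_{p}$ is well defined. If $\eta L\leq\frac12$, then
\begin{equation}\label{sizes}
L\leq\ell(L)\leq L+2\log\frac1\eta,\qquad s\asymp Le^{-L/2},\qquad\xi\asymp\eta L\tau,\qquad v\asymp\frac{L\epsilon^{2}}{\eta}.
\end{equation}

\begin{lemma}\label{Maximizer}
Let $\eta<1$. Then $0\leq\kappa_{\eta}(\epsilon)-\kappa_{\eta}^{(M)}(\epsilon)\ll1/M$. If $a$ attains $\kappa_{\eta}^{(M)}(\epsilon)$, then
$a_{i}>0$ and
\begin{equation}\label{EL}
\sum_{j}\epsilon^{|i-j|}a_{j}^{\beta}=\kappa_{\eta}^{(M)}(\epsilon)a_{i}^{1-\beta}
\end{equation}
for $1\leq i\leq M$. Moreover, with $I_{i}:=-\log a_{i}$,
\begin{equation}\label{moments}
\sum_{i}a_{i}(\eta I_{i})^{k}\ll\epsilon^{2},\qquad k=2,3.
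\end{equation}
\end{lemma}

\begin{proof}
Let $a$ be any probability vector. Cut $\mathbb{Z}$ into intervals of length $M$, with a uniformly random offset.
An interval of mass $m$ contributes at most $\kappa_{\eta}^{(M)}(\epsilon)m^{1+\eta}\leq\kappa_{\eta}^{(M)}(\epsilon)m$ to $F(a)$.
A pair $(i,j)$ is separated with probability at most $|i-j|/M$, and $\sum_{i}(a_{i}a_{i+k})^{\beta}\leq1$ for each $k$.
So the separated pairs contribute $O(1/M)$ on average. This proves the first claim.

If a maximizer had $a_{i}=0$, moving a small mass $t$ to $i$ would gain a term of order $t^{\beta}$ and lose a term of order $t$.
Hence all $a_{i}$ are positive, and \eqref{EL} is the Lagrange condition. Since $\kappa_{\eta}^{(M)}(\epsilon)\geq1$, it gives
\begin{equation*}
2\sqrt{a_{i}}\sinh(\eta I_{i}/2)=a_{i}^{1-\beta}-a_{i}^{\beta}\leq\sum_{j\neq i}\epsilon^{|i-j|}a_{j}^{\beta}.
\end{equation*}
The right-hand side has $\ell^{2}$ norm $O(\epsilon)$, and $t^{2}+t^{3}\ll\sinh^{2}(t/2)$ for $t\geq0$. This proves \eqref{moments}.
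\end{proof}

The next lemma is the key local estimate. It evaluates $\kappa_{p}$ for large primes, and it shows how the value responds to a slowly varying weight.

\begin{lemma}\label{Local}
There is an absolute constant $\delta_{0}>0$ for which the following holds. Let $0<\delta\leq\delta_{0}$ and $1/\delta\leq L\leq\delta/\eta$,
and use the notation of Definition \ref{Param}. Let $\lambda\in\mathbb{R}$ and $\gamma\geq0$ satisfy
$\omega:=(\lambda^{2}+\gamma)L^{2}\leq2\delta$, and put
\begin{equation*}
w(d):=\exp\left(-\lambda d-\frac{\gamma}{2}\min(d^{2},4L^{2})\right).
\end{equation*}
Then, for all probability vectors $a$ and $b$,
\begin{align}\label{LocalBound}
F_{w}&:=\sum_{i,j:\,a_{i}b_{j}>0}\epsilon^{|i-j|}(a_{i}b_{j})^{\beta}w\left(\log\frac{a_{i}}{b_{j}}\right)
\\
&\leq1+2(\xi-\eta\tau)+\frac{v}{2}(\lambda^{2}-\gamma)+O\left(\delta v(\lambda^{2}+\gamma)+\eta s^{3}\right).\nonumber
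\end{align}
Moreover, both $\kappa_{\eta}(\epsilon)$ and $\kappa_{\eta}^{(3)}(\epsilon)$ are equal to
\begin{equation}\label{kappaLarge}
1+2(\xi-\eta\tau)+O(\eta s^{3}).
\end{equation}
\end{lemma}

\begin{proof}
We have $\eta\tau\ll\delta\xi$ and $v(\lambda^{2}+\gamma)=4\xi\omega\ll\delta\xi$. So the main term in \eqref{LocalBound} exceeds $1$,
and we may assume that $F_{w}\geq1$. Put $\theta:=(\beta-\lambda)/(1+\eta)$. Both $\theta$ and $\beta\pm\lambda$ lie in $[\frac13,\frac23]$, and
$\theta=\frac12+O(|\lambda|)$.

\textit{Step 1. Reduction to two variables.} Let $m_{i}:=\theta a_{i}+(1-\theta)b_{i}$, so that $a_{i},b_{i}\leq3m_{i}$.
After a translation, $m_{0}$ is the largest entry of this probability vector. Put $\mu:=1-m_{0}$.
Since $w(d)\leq e^{-\lambda d}$, the $(i,j)$ term of $F_{w}$ is at most
\begin{equation*}
\epsilon^{|i-j|}a_{i}^{\beta-\lambda}b_{j}^{\beta+\lambda}=\epsilon^{|i-j|}\left(a_{i}^{\theta}b_{j}^{1-\theta}\right)^{1+\eta}.
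\end{equation*}
We use the inequality $a_{i}^{\theta}b_{j}^{1-\theta}\leq\theta a_{i}+(1-\theta)b_{j}$ to obtain the first two of the following bounds.
\begin{enumerate}
\item[(a)] The terms with $i=j$ add up to at most $\sum_{i}m_{i}^{1+\eta}\leq m_{0}^{\eta}\leq1-\eta\mu$.
\item[(b)] The terms with $i\neq j$ and $ij\neq0$ add up to $O(\epsilon\mu)$.
\item[(c)] The terms with one index equal to $0$ and the other equal to $k\neq0$ are $O(\epsilon^{|k|}\mu^{\beta-|\lambda|})$.
\end{enumerate}
As $F_{w}\geq1$, we get $\eta\mu\ll\epsilon\mu^{1/2-|\lambda|}$. Since $|\lambda|\log(1/s)\ll1$, it follows that $\mu\ll s^{2}$ and
$\mu^{\beta-|\lambda|}\ll s$.

The terms in (b), and those in (c) with $|k|\geq2$, therefore add up to $O(\eta s^{3})$.
The term $(0,0)$ is at most $(1-\mu)^{1+\eta}\leq1-(1+\eta)\sum_{i\neq0}m_{i}+O(\eta s^{4})$.
For $|i|\geq2$ the term $(i,i)$ is at most $m_{i}$, and it is cancelled by $-(1+\eta)m_{i}$.
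In the terms $(\pm1,0)$ and $(0,\pm1)$ we may replace $a_{0}$ and $b_{0}$ by $1$ at a cost of $O(\epsilon s\mu)$, because $\log w$ is $1$-Lipschitz.
Hence
\begin{equation}\label{Reduction}
F_{w}\leq1+\Phi(a_{1},b_{1})+\Phi(a_{-1},b_{-1})+O(\eta s^{3}),
\end{equation}
where, with $m:=\theta x+(1-\theta)y$,
\begin{equation*}
\Phi(x,y):=-(1+\eta)m+(x^{\theta}y^{1-\theta})^{1+\eta}+\epsilon x^{\beta}w(\log x)+\epsilon y^{\beta}w(-\log y).
\end{equation*}
The last two terms are read as $0$ when $x=0$ or $y=0$, respectively. It remains to show that, for $m\ll s^{2}$,
\begin{equation}\label{PhiBound}
\Phi(x,y)\leq\xi-\eta\tau+\xi L^{2}(\lambda^{2}-\gamma)+O(\delta\xi\omega).
\end{equation}
In doing so we may assume that $\Phi(x,y)\geq\xi/2$.

\textit{Step 2. Localization.} We have $x^{\theta}y^{1-\theta}\leq m-\frac13(\sqrt{x}-\sqrt{y})^{2}$. Indeed, if $\theta\leq\frac12$, then
$m-\theta(\sqrt{x}-\sqrt{y})^{2}=2\theta\sqrt{xy}+(1-2\theta)y\geq x^{\theta}y^{1-\theta}$, and the other case is symmetric. Therefore
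\begin{equation}\label{AMGM}
(x^{\theta}y^{1-\theta})^{1+\eta}\leq m^{1+\eta}-\frac13m^{\eta}(\sqrt{x}-\sqrt{y})^{2}.
\end{equation}
Since $m\ll s^{2}$ and $L$ is large, $m\leq\tau^{1/2}$. So $1-m^{\eta}\geq\frac12(1-\tau^{\eta})$. Using also $\tau^{\pm\lambda}\ll1$, we get
\begin{equation*}
\frac{\xi}{2}\leq\Phi(x,y)\leq-\frac{\xi}{2}\cdot\frac{m}{\tau}-\frac13m^{\eta}(\sqrt{x}-\sqrt{y})^{2}
+O\left(\xi\left(\frac{m}{\tau}\right)^{1/3}+\xi\left(\frac{m}{\tau}\right)^{2/3}\right).
\end{equation*}
This forces $m\asymp\tau$. Then $m^{\eta}\asymp1$, and $(\sqrt{x}-\sqrt{y})^{2}\ll\xi\ll\delta\tau$. Thus $x\asymp y\asymp\tau$.

\textit{Step 3. The difference $x-y$.} Now $|\log x|,|\log y|\leq2L$. So the last two terms of $\Phi$ are
$\epsilon f_{\lambda}(x)$ and $\epsilon f_{-\lambda}(y)$, where $f_{\lambda}(t):=t^{\beta-\lambda}e^{-\gamma(\log t)^{2}/2}$. For $t\asymp\tau$,
\begin{equation*}
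f_{\pm\lambda}'(t)=t^{\beta-1}(\beta+O(\sqrt{\omega})),\qquad f_{\pm\lambda}''(t)\ll\tau^{\beta-2}.
\end{equation*}
Write $x=m+(1-\theta)\tau z$ and $y=m-\theta\tau z$. Since $1-2\theta\ll\sqrt{\omega}$, Taylor's formula gives
\begin{equation*}
\epsilon f_{\lambda}(x)+\epsilon f_{-\lambda}(y)=\epsilon f_{\lambda}(m)+\epsilon f_{-\lambda}(m)+O\left(\xi\sqrt{\omega}|z|+\xi z^{2}\right).
\end{equation*}
The quantity subtracted in \eqref{AMGM} is $\gg\tau z^{2}\gg\xi z^{2}/\delta$. Maximizing over $z$, we find that
\begin{equation*}
\Phi(x,y)\leq-(1+\eta)m+m^{1+\eta}+2\epsilon m^{\beta}\cosh(\lambda\log m)e^{-\gamma(\log m)^{2}/2}+O(\delta\xi\omega).
\end{equation*}

\textit{Step 4. The mean $m$.} As $\log m=-L+O(1)$ and $1/L\leq\delta$,
\begin{equation*}
\cosh(\lambda\log m)e^{-\gamma(\log m)^{2}/2}=1+\frac{L^{2}}{2}(\lambda^{2}-\gamma)+O(\delta\omega).
\end{equation*}
With $\Phi_{0}(m):=-(1+\eta)m+m^{1+\eta}+2\epsilon m^{\beta}$, this yields
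\begin{equation*}
\Phi(x,y)\leq\Phi_{0}(m)+\xi L^{2}(\lambda^{2}-\gamma)+O\left(\xi\omega\left|\frac{m}{\tau}-1\right|+\delta\xi\omega\right).
\end{equation*}
By Definition \ref{Param}, $\Phi_{0}(\tau)=\xi-\eta\tau$ and $\Phi_{0}'(\tau)=0$. For $t\asymp\tau$,
\begin{equation*}
-\Phi_{0}''(t)=(1+\eta)\left((1-\beta)\epsilon t^{\beta-2}-\eta t^{\eta-1}\right)\gg\xi/\tau^{2},
\end{equation*}
because $\eta\tau\ll\delta\xi$. Hence $\Phi_{0}(\tau)-\Phi_{0}(m)\gg\xi(m/\tau-1)^{2}$. Maximizing over $m$ costs a further
$O(\xi\omega^{2})=O(\delta\xi\omega)$. This proves \eqref{PhiBound}, and \eqref{LocalBound} follows from \eqref{Reduction}.

The upper bound in \eqref{kappaLarge} is the case $\lambda=\gamma=0$. For the lower bound, the vector $a=(\tau,1-2\tau,\tau)$ has
\begin{equation*}
F(a)\geq(1-2\tau)^{1+\eta}+2\tau^{1+\eta}+4\xi(1-2\tau)\geq1+2\Phi_{0}(\tau)-8\xi\tau,
\end{equation*}
and $\xi\tau\ll\eta s^{3}$.
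\end{proof}

\begin{lemma}\label{Tail}
For each $c>0$ and all sufficiently small $\eta$,
\begin{equation*}
\sum_{p>e^{c/\eta}}\log\kappa_{p}\ll_{c}1.
\end{equation*}
The function $\log Z_{\eta}$ is finite and convex on $(0,1]$.
\end{lemma}

\begin{proof}
Let $\epsilon=p^{-1/2}$ with $p>e^{c/\eta}$, and let $F(a)\geq1$. Put $\mu=1-\max_{i}a_{i}$. The bounds (a)--(c) above, with $a=b$ and
$\lambda=\gamma=0$, do not depend on the size of $L$. They give $F(a)\leq\sum_{i}a_{i}^{1+\eta}+O(\epsilon\mu^{\beta})$, and hence
$\mu\ll\epsilon^{2}/\eta^{2}$. For small $\eta$ this implies $\mu\leq p^{-1/2}$, so $\mu^{\eta}\leq e^{-c/2}$. Therefore
\begin{equation*}
F(a)\leq1-(1-e^{-c/2})\mu+O(\epsilon\mu^{\beta})\leq1+O_{c}(\epsilon^{1/(1-\beta)})\leq1+O_{c}(p^{-1-\eta}).
\end{equation*}
Chebyshev's bound for the number of primes shows that $\sum_{p>e^{c/\eta}}p^{-1-\eta}\ll_{c}1$.
Lastly, $\log F(a)$ is convex and non-increasing in $\eta$ for each $a$, so the same is true of $\log\kappa_{p}$.
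\end{proof}

\begin{lemma}\label{Limit}
As $\eta\rightarrow0$, we have $\eta^{-1}\log\kappa_{\eta}(s\eta)\rightarrow g(s)$, uniformly for $s$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
Fix $s$ and let $\epsilon=s\eta$. Expanding $F(a)$ to first order in $\eta$, for each fixed $a$, shows that the lower limit is at least $g(s)$.
Conversely, let $a$ attain $\kappa_{\eta}^{(M)}(\epsilon)$, where $M=\lceil\eta^{-2}\rceil$. By \eqref{moments},
\begin{equation*}
\sum_{i}a_{i}^{1+\eta}=\sum_{i}a_{i}e^{-\eta I_{i}}\leq1+\eta\sum_{i}a_{i}\log a_{i}+O(\epsilon^{2}).
\end{equation*}
The terms of $F(a)$ with $i\neq j$ add up to at most $2\epsilon\sum_{i}\sqrt{a_{i}a_{i+1}}+O(\epsilon^{2})$. So Lemma \ref{Maximizer} gives
$\kappa_{\eta}(\epsilon)\leq1+\eta g(s)+O(\epsilon^{2}+\eta^{2})$. The convergence is locally uniform because the functions are
increasing in $s$ and $g$ is continuous.
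\end{proof}

\begin{proof}[Proof of Theorem \ref{SizeThm}]
Put $Y:=2\log(1/\eta)$. Given $\epsilon$, write $s=\epsilon/\eta$ and $x:=2\log(1/s)$. Suppose first that $x\geq1/\delta_{0}$ and
$\epsilon^{2}\geq e^{-\delta_{0}/\eta}$. By \eqref{sizes}, $\epsilon$ corresponds to some $L\in[1/\delta_{0},\delta_{0}/\eta]$. We have
$x=L-2\log L+O(1)$ and $\tau=\epsilon^{2}(\eta L)^{-2}(1+O(\eta^{2}L^{2}))$. Hence
$\xi-\eta\tau=\epsilon^{2}(L-1)/(\eta L^{2})+O(\epsilon^{2})$, and \eqref{kappaLarge} gives
\begin{equation}\label{smalls}
\log\kappa_{\eta}(\epsilon)=\frac{2\epsilon^{2}}{\eta}\left(\frac1x+O\left(\frac{\log x}{x^{2}}\right)\right)+O(\epsilon^{2}).
\end{equation}
Letting $\eta\rightarrow0$ with $s$ fixed, we get $g(s)=2s^{2}(1/x+O(x^{-2}\log x))$ for small $s$. Together with $g(s)\leq2s$, this shows that $c_{*}$ exists.

Fix a small $s_{0}$ and a large $s_{1}$, and let $x_{0}=2\log(1/s_{0})$. We sort the primes by the value of $s=p^{-1/2}/\eta$, and let
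$\eta\rightarrow0$. The primes with $s>s_{1}$ contribute $O(1/(s_{1}\eta Y))$ to $\log Z_{\eta}$, because $\log\kappa_{p}\ll p^{-1/2}$.
By Lemma \ref{Limit} and the prime number theorem, those with $s_{0}<s\leq s_{1}$ contribute
\begin{equation*}
\frac{2}{\eta Y}\left(\int_{s_{0}}^{s_{1}}\frac{g(s)}{s^{3}}ds+o(1)\right).
\end{equation*}
For the remaining primes, $x=\log p-Y\geq x_{0}$. We use \eqref{smalls} for $p\leq e^{\delta_{0}/\eta}$, and Lemma \ref{Tail} beyond.
The terms $O(\epsilon^{2})$ add up to $O(Y)$, and extending the sum of the other terms in \eqref{smalls} to all $p>e^{\delta_{0}/\eta}$
changes it by $O(1)$. Partial summation from $\sum_{p\leq t}1/p=\log\log t+\text{const}+O(1/\log^{2}t)$ then gives the contribution
\begin{align*}
&\frac{2}{\eta}\int_{x_{0}}^{\infty}\left(\frac1x+O\left(\frac{\log x}{x^{2}}\right)\right)\frac{dx}{x+Y}+O\left(\frac{1}{\eta Y^{2}}\right)
\\
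&\qquad=\frac{2}{\eta Y}\left(\log Y-\log x_{0}+O\left(\frac{\log x_{0}}{x_{0}}\right)+o(1)\right).
\end{align*}
We add the three contributions, and let $s_{0}\rightarrow0$ and $s_{1}\rightarrow\infty$. This proves \eqref{Zeta}.

For $\eta\in[\eta_{N}/2,2\eta_{N}]$ we have $Y=\log_{2}N+O(\log_{3}N)$. So, uniformly in this interval,
\begin{align}\label{Objective}
\log(N^{\eta}Z_{\eta})&=\eta\log N+\frac{2(\log_{3}N+c_{*}+o(1))}{\eta\log_{2}N}
\\
&=\eta_{N}\log N\left(\frac{\eta}{\eta_{N}}+\frac{\eta_{N}}{\eta}+o(1)\right).\nonumber
\end{align}
The left-hand side is convex, and it is larger at both endpoints than at $\eta_{N}$. Its minimum over $(0,1]$ is therefore attained in the interval.
Minimizing the first line of \eqref{Objective} gives \eqref{ZN}.
\end{proof}

\section{Proofs of the Upper Bounds}\label{UpperProofs}

The formula $K(x,y)=\prod_{p}p^{-|\operatorname{ord}_{p}x-\operatorname{ord}_{p}y|/2}$ extends $K$ to the positive rationals.
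The kernel $\epsilon^{|i-j|}$ is positive definite, since the numbers $\epsilon^{|i|}$ are the Fourier coefficients of the Poisson kernel.
Hence $K$ is positive definite too.

\begin{definition}
For finitely supported functions $f_{1},f_{2}$, let
\begin{equation*}
S(f_{1},f_{2}):=\sum_{x,y}K(x,y)f_{1}(x)f_{2}(y),
\end{equation*}
and for finite sets let $S(A,B):=S(1_{A},1_{B})$. For a set $\mathcal{Q}$ of primes, let $\mathbb{G}_{\mathcal{Q}}$ be the multiplicative group that it generates,
and let $\kappa_{\mathcal{Q}}:=\prod_{p\in\mathcal{Q}}\kappa_{p}$.
\end{definition}

\begin{lemma}\label{Product}
If $f_{1},f_{2}\geq0$ are finitely supported functions on $\mathbb{G}_{\mathcal{Q}}$, then
\begin{equation*}
S(f_{1},f_{2})\leq\kappa_{\mathcal{Q}}\|f_{1}\|_{1/\beta}\|f_{2}\|_{1/\beta}.
\end{equation*}
Consequently $\Lambda(N)\leq Z(N)$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal{Q}$ is finite, and we argue by induction, the empty set being trivial. Take $p\in\mathcal{Q}$. Let $a_{i}$ and $b_{i}$
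be the sums of $f_{1}^{1/\beta}$ and $f_{2}^{1/\beta}$ over $\{\operatorname{ord}_{p}=i\}$. By homogeneity we may assume that $a$ and $b$
are probability vectors. The induction hypothesis gives
\begin{equation*}
S(f_{1},f_{2})\leq\kappa_{\mathcal{Q}\setminus\{p\}}\sum_{i,j}p^{-|i-j|/2}(a_{i}b_{j})^{\beta}.
\end{equation*}
By positive definiteness, the last sum is at most $\sqrt{F(a)F(b)}\leq\kappa_{p}$. For the second claim, H\"{o}lder's inequality gives
$\|f\|_{1/\beta}^{2}\leq N^{\eta}\|f\|_{2}^{2}$ when $f$ is supported on $N$ points.
\end{proof}

To gain the factor $\eta$ for sets, we strengthen the induction hypothesis by a Gaussian profile with exponential tails.

\begin{definition}
For $T,R>0$ and $u\in\mathbb{R}$, let
\begin{equation*}
\varphi_{T,R}(u):=\max_{|\lambda|\leq R}\left(\lambda u-\frac{T\lambda^{2}}{2}\right).
\end{equation*}
A finite set $\mathcal{Q}$ of primes is $(T,R,D)$-admissible if, for all nonempty finite sets $A,B\subset\mathbb{G}_{\mathcal{Q}}$,
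\begin{equation*}
S(A,B)\leq D\kappa_{\mathcal{Q}}(|A||B|)^{\beta}\exp\left(-\varphi_{T,R}\left(\log\frac{|A|}{|B|}\right)\right).
\end{equation*}
\end{definition}

The function $\varphi_{T,R}$ is convex and non-negative. It equals $u^{2}/(2T)$ for $|u|\leq RT$, and its derivative is the maximizing $\lambda$,
which is the point of $[-R,R]$ closest to $u/T$. It increases with $R$, so admissibility is preserved when $R$ is decreased.
The empty set is $(T,R,1)$-admissible for all $T$ and $R$.

\begin{lemma}\label{Step}
There are absolute constants $\delta_{1},C>0$ for which the following holds. Let $\mathcal{Q}$ be $(T,R,D)$-admissible with $T\geq1$, and let
$p\notin\mathcal{Q}$. Suppose that $L=L_{p}$ and some $\delta\leq\delta_{1}$ satisfy
\begin{equation}\label{Conditions}
\frac1\delta\leq L\leq\frac{\delta}{\eta},\qquad R^{2}L^{2}\leq\delta,\qquad\delta R^{2}T\geq1,\qquad e^{-L/2}\leq\frac{\delta}{T}.
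\end{equation}
Then $\mathcal{Q}\cup\{p\}$ is $(T',R,D')$-admissible, where
\begin{equation*}
T+v_{p}\leq T'\leq2T\qquad\text{and}\qquad D'\sqrt{T'}\leq D\sqrt{T}\,(T'/T)^{C\delta}.
\end{equation*}
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_{T,R}$, $v=v_{p}$ and $\epsilon=p^{-1/2}$. The conditions imply that $L^{2}/T\leq\delta^{2}$ and $RT\geq4L$.
Let $A,B\subset\mathbb{G}_{\mathcal{Q}\cup\{p\}}$ be nonempty and finite, and put $u=\log(|A|/|B|)$. Let $a_{i}$ and $b_{i}$ be the proportions of
their elements with $\operatorname{ord}_{p}=i$. Admissibility of $\mathcal{Q}$, applied to each pair of these classes, gives
\begin{equation}\label{Recursion}
S(A,B)\leq D\kappa_{\mathcal{Q}}(|A||B|)^{\beta}\sum_{i,j:\,a_{i}b_{j}>0}\epsilon^{|i-j|}(a_{i}b_{j})^{\beta}e^{-\varphi(u+\log(a_{i}/b_{j}))}.
\end{equation}
Let $\lambda=\varphi'(u)$. Let $\gamma=1/T$ if $|u|\leq RT/2$, and $\gamma=0$ otherwise. For every real $d$,
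\begin{equation*}
\varphi(u+d)\geq\varphi(u)+\lambda d+\frac{\gamma}{2}\min(d^{2},4L^{2}).
\end{equation*}
This follows from convexity and from the fact that $\varphi''=1/T$ on $(u-2L,u+2L)$ when $\gamma\neq0$. Also $(\lambda^{2}+\gamma)L^{2}\leq2\delta$,
so Lemma \ref{Local} applies. By \eqref{sizes} and \eqref{Conditions}, $\eta s^{3}\ll ve^{-L/2}\leq\delta v/T$, and $\kappa_{p}=1+O(\delta)$.
Comparing \eqref{LocalBound} with \eqref{kappaLarge}, we see that the sum in \eqref{Recursion} is at most
\begin{equation*}
\kappa_{p}\exp\left(-\varphi(u)+\frac{v}{2}(\lambda^{2}-\gamma)+O\left(\delta v\left(\lambda^{2}+\frac1T\right)\right)\right).
\end{equation*}
If $\gamma=0$, then $|\lambda|\geq R/2$, and so $1/T\leq\delta R^{2}\leq4\delta\lambda^{2}$. In both cases, then, the sum is at most
\begin{equation}\label{OneStep}
\kappa_{p}\exp\left(-\varphi(u)+(1+C_{1}\delta)\frac{v\lambda^{2}}{2}-(1-C_{1}\delta)\frac{v}{2T}\right),
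\end{equation}
with an absolute constant $C_{1}\geq1$.

Put $h=(1+2C_{1}\delta)v$ and $T'=T+h$. Since $v\ll\delta L^{2}e^{-L}$, we have $h/T\leq\delta/4$ if $\delta_{1}$ is small enough.
Let $\lambda'$ be the maximizer in the definition of $\varphi_{T',R}(u)$. Then $|\lambda'|\geq|\lambda|T/T'$, and therefore
\begin{equation*}
\varphi_{T',R}(u)\leq\varphi(u)-\frac{h\lambda'^{2}}{2}\leq\varphi(u)-\left(1-\frac{2h}{T}\right)\frac{h\lambda^{2}}{2}
\leq\varphi(u)-(1+C_{1}\delta)\frac{v\lambda^{2}}{2}.
\end{equation*}
By \eqref{Recursion} and \eqref{OneStep}, the set $\mathcal{Q}\cup\{p\}$ is $(T',R,D')$-admissible with
\begin{equation*}
D'=D\exp\left(-(1-C_{1}\delta)\frac{v}{2T}\right)\leq D\exp\left(-(1-3C_{1}\delta)\frac{h}{2T}\right)\leq D\left(\frac{T'}{T}\right)^{-(1-3C_{1}\delta)/2}.
\end{equation*}
This is the required bound, with $C=3C_{1}/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SetThm}]
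By Lemma \ref{Product}, we may assume that $\eta$ is smaller than any given absolute constant. Let $C_{0}\geq1$ be a large absolute constant, and put
\begin{equation*}
J_{k}:=2^{k/4}+C_{0}\eta2^{k},\qquad\delta(k):=2^{1-k/2}J_{k},\qquad R_{k}:=\left(\delta(k)2^{k}\right)^{-1/2}.
\end{equation*}
Let $k_{0}$ be a large absolute constant with $2^{-k_{0}/4}\leq\delta_{1}/4$. Let $k_{1}$ be the largest integer with
$C_{0}\eta2^{k_{1}/2}\leq\delta_{1}/4$, so that $2^{k_{1}}\asymp\eta^{-2}$. For $k_{0}\leq k\leq k_{1}$ we have $\delta(k)\leq\delta_{1}$, and
the sum of these $\delta(k)$ is $O(1)$. The sequence $R_{k}$ decreases, and $2^{1/4}J_{k}\leq J_{k+1}\leq2J_{k}$. Let
\begin{equation*}
\mathcal{P}_{k}:=\{p:J_{k}\leq L_{p}<J_{k+1}\}.
\end{equation*}

If $p\in\mathcal{P}_{k}$ and $2^{k}\leq T<2^{k+1}$, then \eqref{Conditions} holds with $\delta=\delta(k)$ and $R=R_{k}$.
Indeed, $2^{k/4}\leq L_{p}\leq\delta(k)2^{k/2}$ and $\eta2^{k/2}\leq1$ give the first two conditions, and the third is immediate. The fourth follows from
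$\delta(k)/T\geq2^{-5k/4}\geq L_{p}^{-5}$.

Next we check that there are enough primes, in the sense that
\begin{equation}\label{Enough}
\sum_{p\in\mathcal{P}_{k}}v_{p}\geq2^{k}.
\end{equation}
Since $\ell'\geq\frac12$, the set $\mathcal{P}_{k}$ consists of the primes whose logarithm lies in an interval of length at least $J_{k}/12$.
By \eqref{sizes}, this interval lies below $2J_{k}+2\log(1/\eta)$. Mertens' estimate $\sum_{p\leq t}(\log p)/p=\log t+O(1)$ and the relation
$v_{p}\asymp L_{p}/(\eta p)$ give
\begin{equation*}
\sum_{p\in\mathcal{P}_{k}}v_{p}\gg\frac{J_{k}^{2}}{\eta(J_{k}+\log(1/\eta))},
\end{equation*}
with a constant independent of $C_{0}$. If $J_{k}\geq\log(1/\eta)$, the right-hand side is at least $C_{0}2^{k-1}$. Otherwise
$2^{k}\leq\log^{4}(1/\eta)$, while the right-hand side is at least $1/(2\eta\log(1/\eta))$. So \eqref{Enough} holds if $C_{0}$ is large and $\eta$ is small.

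Start with $\mathcal{Q}=\emptyset$, $T=2^{k_{0}}$ and $D=1$, and proceed in stages $k=k_{0},\ldots,k_{1}$.
Stage $k$ begins with a $(T,R_{k},D)$-admissible set, where $2^{k}\leq T<2^{k+1}$. Using Lemma \ref{Step}, we add primes from $\mathcal{P}_{k}$
until $T\geq2^{k+1}$ for the first time. This is possible by \eqref{Enough}. At that moment $T<2^{k+2}$, and $D\sqrt{T}$ has grown during the
stage by a factor of at most $4^{C\delta(k)}$. We then replace $R_{k}$ by $R_{k+1}$ and continue.
At the end, $D\sqrt{T}\ll1$ and $T\asymp\eta^{-2}$. Since $\varphi_{T,R}\geq0$, we have found a finite set $\mathcal{Q}$ such that
\begin{equation}\label{Inner}
S(A',B')\ll\eta\kappa_{\mathcal{Q}}(|A'||B'|)^{\beta}\qquad\text{for all finite $A',B'\subset\mathbb{G}_{\mathcal{Q}}$}.
\end{equation}

Now let $\mathcal{Q}'$ be the set of all other primes. For $x\in\mathbb{G}_{\mathcal{Q}'}$, put $A_{x}=x^{-1}A\cap\mathbb{G}_{\mathcal{Q}}$, and define
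$B_{x}$ in the same way. By \eqref{Inner} and Lemma \ref{Product},
\begin{align*}
S(A,B)&=\sum_{x,y\in\mathbb{G}_{\mathcal{Q}'}}K(x,y)S(A_{x},B_{y})
\\
&\ll\eta\kappa_{\mathcal{Q}}\sum_{x,y\in\mathbb{G}_{\mathcal{Q}'}}K(x,y)(|A_{x}||B_{y}|)^{\beta}\leq\eta Z_{\eta}(|A||B|)^{\beta}.\qedhere
\end{align*}
\end{proof}

\section{Proofs of the Lower Bounds}\label{LowerProofs}

We now carry out the construction sketched in Section \ref{MainSection}. Let $C_{2}$ be a large absolute constant, to be fixed in
Lemma \ref{Window}, and let $N$ be large in terms of $C_{2}$.

\begin{definition}
Let $W:=C_{2}/\eta_{N}$, and let $\mathcal{R}$ be the set of primes up to $\exp(\delta_{0}/(2\eta_{N}))$. For $p\in\mathcal{R}$, put
$M_{p}:=\lceil\eta_{N}^{-10}\rceil$ if $p\leq\eta_{N}^{-10}$, and $M_{p}:=3$ otherwise. Let
\begin{equation*}
\kappa_{p}^{*}:=\kappa_{\eta}^{(M_{p})}(p^{-1/2}),\qquad Z_{\eta}^{*}:=\prod_{p\in\mathcal{R}}\kappa_{p}^{*}.
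\end{equation*}
\end{definition}

Uniformly for $\eta\in[\eta_{N}/2,2\eta_{N}]$, we have
\begin{equation}\label{Truncation}
Z_{\eta}^{*}\asymp Z_{\eta}.
\end{equation}
Indeed, the primes $p\leq\eta_{N}^{-10}$ lose $O(\sum_{p}1/M_{p})=O(1)$ in the logarithm, by Lemma \ref{Maximizer}. The other primes in $\mathcal{R}$
lose $O(\eta^{-2}\sum_{p>\eta_{N}^{-10}}p^{-3/2})=O(1)$, by \eqref{kappaLarge}. The primes outside $\mathcal{R}$ lose $O(1)$, by Lemma \ref{Tail}.

The maximizers in \eqref{kappa} need not be unique, so some care is needed to match their entropy to $\log N$.

\begin{lemma}\label{Entropy}
There are $\eta\in[\eta_{N}/2,2\eta_{N}]$ and vectors $a^{(p)}$ attaining $\kappa_{p}^{*}$, for $p\in\mathcal{R}$, whose total entropy
$H:=-\sum_{p}\sum_{i}a_{i}^{(p)}\log a_{i}^{(p)}$ satisfies
\begin{equation*}
\log N-3W\leq H\leq\log N-2W.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\eta$ minimize $\eta(\log N-2W)+\log Z_{\eta}^{*}$ on $[\eta_{N}/2,2\eta_{N}]$. By \eqref{Objective} and \eqref{Truncation}, it is an interior point.
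The function $\log F(a)$ and its derivative in $\eta$ are jointly continuous, and $a$ ranges over a compact simplex.
By Danskin's theorem \cite{Danskin}, the right and left derivatives of $\log\kappa_{p}^{*}$ are the largest and the smallest values of
$\partial_{\eta}\log F(a)$ over the maximizers $a$. By \eqref{EL}, this value is $\sum_{i}a_{i}\log a_{i}$.

Since $\eta$ is a minimum, choosing a maximizer of least entropy at every prime gives a total of at most $\log N-2W$.
Choosing one of greatest entropy at every prime gives at least $\log N-2W$. Pass from the first choice to the second, one prime at a time.
Each change is at most $\log M_{p}\leq W$, so one of the choices has the required total.
\end{proof}

Fix this $\eta$ and these vectors. Let $(i_{p},j_{p})$, for $p\in\mathcal{R}$, be independent pairs with laws
\begin{equation*}
\pi_{p}(i,j):=\frac{1}{\kappa_{p}^{*}}p^{-|i-j|/2}\left(a_{i}^{(p)}a_{j}^{(p)}\right)^{\beta}.
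\end{equation*}
By \eqref{EL}, both marginals of $\pi_{p}$ are $a^{(p)}$. So the random integers $X=\prod_{p}p^{i_{p}}$ and $X'=\prod_{p}p^{j_{p}}$ have a common
law $\nu$, and
\begin{equation}\label{PairLaw}
\mathbb{P}(X=x,X'=y)=\frac{1}{Z_{\eta}^{*}}K(x,y)\nu(x)^{\beta}\nu(y)^{\beta}.
\end{equation}
Put $I(x):=-\log\nu(x)$, $U_{p}:=-\log a_{i_{p}}^{(p)}$ and $V_{p}:=-\log a_{j_{p}}^{(p)}$. Then $U:=I(X)=\sum_{p}U_{p}$ and
$V:=I(X')=\sum_{p}V_{p}$ both have mean $H$.

\begin{lemma}\label{MomentSums}
With constants independent of $C_{2}$,
\begin{equation*}
\max_{p}\mathbb{E}[U_{p}^{2}]\ll\eta^{-2},\qquad\sum_{p}\mathbb{E}[U_{p}^{3}]\ll\eta^{-3},\qquad\sum_{p}\mathbb{E}[(U_{p}-V_{p})^{2}]\ll\eta^{-2}.
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{moments}, $\mathbb{E}[U_{p}^{k}]\ll\eta^{-k}/p$ for $k=2,3$. This gives the first bound. It also handles the primes with
$\eta^{-1/2}<p\leq\eta_{N}^{-10}$ in the two sums, because their reciprocals have bounded sum and $\mathbb{E}[(U_{p}-V_{p})^{2}]\leq2\mathbb{E}[U_{p}^{2}]$.
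For $p\leq\eta^{-1/2}$ we use $\mathbb{P}(U_{p}>\log M_{p}+t)\leq e^{-t}$. It gives $\mathbb{E}[U_{p}^{k}]\ll\log^{k}(1/\eta)$, which is more than enough.

Now let $p>\eta_{N}^{-10}$, so that $M_{p}=3$. Write $a=a^{(p)}$, $I_{i}=-\log a_{i}$ and $\epsilon=p^{-1/2}$.
The left-hand side of \eqref{EL} is at least $\epsilon^{2}/3$, so $I_{i}\ll\log p$ for each $i$. Hence
$\mathbb{E}[U_{p}^{3}]\ll(\log p)/(\eta^{2}p)$. By \eqref{moments}, we also have $\sqrt{a_{i}}I_{i}\ll\epsilon/\eta$. Therefore
\begin{equation*}
\mathbb{E}[(U_{p}-V_{p})^{2}]\leq2\sum_{i}a_{i}^{\beta}I_{i}^{2}\sum_{j\neq i}\epsilon^{|i-j|}a_{j}^{\beta}
\ll\epsilon\log p\sum_{i}\sqrt{a_{i}}I_{i}\ll\frac{\log p}{\eta p}.
\end{equation*}
Since $\sum_{p\in\mathcal{R}}(\log p)/p\ll1/\eta$, the lemma follows.
\end{proof}

\begin{lemma}\label{Window}
If $C_{2}$ is large enough, then
\begin{equation*}
\mathbb{P}(|U-H|\leq W,\ |V-H|\leq W)\gg\mathbb{P}(|U-H|\leq W)>0.
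\end{equation*}
\end{lemma}

\begin{proof}
Let $\sigma^{2}$ be the variance of $U$, and put $q:=\min(1,W/\sigma)$. We claim that, with constants independent of $C_{2}$,
\begin{equation}\label{Concentration}
\mathbb{P}(|U-H|\leq W/2)\gg q,\qquad\mathbb{P}(U\in J)\ll q,\qquad\mathbb{P}(U-U_{p}\in J)\ll q,
\end{equation}
for every $p\in\mathcal{R}$ and every interval $J$ of length $2W$. If $\sigma\leq W/4$, then $q=1$ and the claim follows from Chebyshev's inequality.
Let $\sigma>W/4$. By Lemma \ref{MomentSums}, $U-U_{p}$ has variance at least $\sigma^{2}/2$ when $C_{2}$ is large.
The Berry--Esseen theorem \cite[Section XVI.5]{Feller} says that the distribution function of a sum of independent variables differs from the
Gaussian one with the same mean and variance by at most a constant times the sum of the centered absolute third moments,
divided by the cube of the standard deviation. For $U$ and for $U-U_{p}$ this error is $O((\eta\sigma)^{-3})=O(q/C_{2}^{3})$.
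The corresponding Gaussian probabilities satisfy \eqref{Concentration}, so the claim follows.

Let $\Pi_{p}$ be the Markov operator on $L^{2}(\nu)$ that resamples the exponent of $p$ according to $\pi_{p}$.
These operators are self-adjoint and they commute. Their spectra lie in $[0,1]$, because $\pi_{p}$ is a positive definite kernel. Hence
\begin{equation}\label{Dirichlet}
1-\prod_{p}\Pi_{p}\leq\sum_{p}(1-\Pi_{p})
\end{equation}
in the sense of quadratic forms. Let $\chi(u):=\max(0,1-|u-H|/W)$. Applying \eqref{Dirichlet} to the function $\chi\circ I$, we get
\begin{equation*}
\mathbb{E}[\chi(U)^{2}]-\mathbb{E}[\chi(U)\chi(V)]\leq\frac12\sum_{p}\mathbb{E}\left[\left(\chi(U)-\chi(U-U_{p}+V_{p})\right)^{2}\right].
\end{equation*}
The variable $U-U_{p}$ is independent of $(U_{p},V_{p})$. Given this pair, the difference inside the square is at most $|U_{p}-V_{p}|/W$ in absolute value,
and it vanishes unless $U-U_{p}$ lies in one of two intervals of length $2W$. By \eqref{Concentration} and Lemma \ref{MomentSums}, the right-hand side is
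$O(q/C_{2}^{2})$. On the other hand, $\mathbb{E}[\chi(U)^{2}]\gg q$. So $\mathbb{E}[\chi(U)\chi(V)]\gg q$ for large $C_{2}$.
Since $\chi\leq1_{[H-W,H+W]}$ and $\mathbb{P}(|U-H|\leq W)\ll q$, the lemma follows.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{MainThm}]
Lemma \ref{Product} gives $\Lambda(N)\leq Z(N)$. By Theorem \ref{SizeThm}, the infimum defining $Z(N)$ is attained at a point comparable to $\eta_{N}$.
Theorem \ref{SetThm}, applied at that point with $A=B$, gives $\Gamma(N)\ll\eta_{N}Z(N)$.

For the lower bounds, take $\eta$ and $\nu$ as in this section. Let $f(x):=\nu(x)^{\beta}$ if $|I(x)-H|\leq W$, and $f(x):=0$ otherwise.
By Lemma \ref{Entropy}, on the support of $f$ we have
\begin{equation*}
\log N-4W\leq I(x)\leq\log N.
\end{equation*}
In particular $\nu(x)\geq1/N$ there, so the support has at most $N$ points. Since $\eta W\ll1$,
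\begin{equation*}
\|f\|_{2}^{2}=\mathbb{E}\left[e^{-\eta U}1_{|U-H|\leq W}\right]\ll N^{-\eta}\,\mathbb{P}(|U-H|\leq W).
\end{equation*}
By \eqref{PairLaw}, $S(f,f)=Z_{\eta}^{*}\,\mathbb{P}(|U-H|\leq W,\ |V-H|\leq W)$. Lemma \ref{Window} and \eqref{Truncation} now give
\begin{equation}\label{Lower}
S(f,f)\gg N^{\eta}Z_{\eta}\|f\|_{2}^{2}\geq Z(N)\|f\|_{2}^{2}.
\end{equation}
Thus $\Lambda(N)\gg Z(N)$.

To pass to sets we split $f$ into level sets, as in Theorem 5 of \cite{ABS}. Note first that $\Gamma(n)\leq2\Gamma(N)$ for $n\leq N$. This is seen by taking
$\lfloor N/n\rfloor$ disjoint dilates of a set of size $n$, and adding further points. For $j\in\mathbb{Z}$, let $A_{j}$ be the set of points in the support of $f$ with
$j\leq I(x)<j+1$. At most $2W+2$ of these sets are nonempty, and $f\leq\sum_{j}e^{-\beta j}1_{A_{j}}\leq ef$.
The kernel $K$ has positive entries and is positive definite. So the triangle inequality and the Cauchy--Schwarz inequality give
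\begin{equation*}
S(f,f)\leq\left(\sum_{j}e^{-\beta j}\sqrt{2\Gamma(N)|A_{j}|}\right)^{2}\ll W\Gamma(N)\|f\|_{2}^{2}.
\end{equation*}
Comparing this with \eqref{Lower}, we conclude that $\Gamma(N)\gg Z(N)/W\gg\eta_{N}Z(N)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS}
Aistleitner, C., I. Berkes and K. Seip. (2015).
GCD sums from Poisson integrals and systems of dilated functions.
\textit{J. Eur. Math. Soc.} \textbf{17}, 1517-1546.

\bibitem{BR}
Bahadur, R. R. and R. Ranga Rao. (1960).
On deviations of the sample mean.
\textit{Ann. Math. Statist.} \textbf{31}, 1015-1027.

\bibitem{Beckner}
Beckner, W. (1975).
Inequalities in Fourier analysis.
\textit{Ann. of Math.} \textbf{102}, 159-182.

\bibitem{Bobkov}
Bobkov, S. G. (1997).
An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space.
\textit{Ann. Probab.} \textbf{25}, 206-214.

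\bibitem{Bonami}
Bonami, A. (1970).
\'{E}tude des coefficients de Fourier des fonctions de $L^{p}(G)$.
\textit{Ann. Inst. Fourier}. \textbf{20}, 335-402.

\bibitem{BHS}
Bondarenko, A., T. Hilberdink and K. Seip. (2016).
G\'{a}l-type GCD sums beyond the critical line.
\textit{J. Number Theory}. \textbf{166}, 93-104.

\bibitem{BS1}
Bondarenko, A. and K. Seip. (2015).
GCD sums and complete sets of square-free numbers.
\textit{Bull. London Math. Soc.} \textbf{47}, 29-41.

\bibitem{BS2}
Bondarenko, A. and K. Seip. (2017).
Large greatest common divisor sums and extreme values of the Riemann zeta function.
\textit{Duke Math. J.} \textbf{166}, 1685-1701.

\bibitem{BT}
de la Bret\`{e}che, R. and G. Tenenbaum. (2019).
Sommes de G\'{a}l et applications.
\textit{Proc. London Math. Soc.} \textbf{119}, 104-134.

\bibitem{Danskin}
Danskin, J. M. (1966).
The theory of max-min, with applications.
\textit{SIAM J. Appl. Math.} \textbf{14}, 641-664.

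\bibitem{DMN}
De, A., E. Mossel and J. Neeman. (2016).
Majority is stablest: discrete and SoS.
\textit{Theory of Computing}. \textbf{12}, Article 4.

\bibitem{DH}
Dyer, T. and G. Harman. (1986).
Sums involving common divisors.
\textit{J. London Math. Soc.} \textbf{34}, 1-11.

\bibitem{Feller}
Feller, W.
\textit{An Introduction to Probability Theory and Its Applications}, Volume II, 2nd Edition, Wiley, New York, 1971.

\bibitem{FF}
Fern\'{a}ndez, J. L. and P. Fern\'{a}ndez. (2015).
Asymptotic normality and greatest common divisors.
\textit{Int. J. Number Theory}. \textbf{11}, 89-126.

\bibitem{Gal}
G\'{a}l, I. S. (1949).
A theorem concerning Diophantine approximations.
\textit{Nieuw Arch. Wiskunde}. \textbf{23}, 13-38.

\bibitem{GW}
Green, B. and A. Walker. (2021).
Extremal problems for GCDs.
\textit{Combin. Probab. Comput.} \textbf{30}, 922-929.

\bibitem{HM}
Hauke-Treuer, M. and M. Munsch. (2026).
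Diophantine approximation with restricted denominators, metric gaps, and GCD sums of rough numbers.
\textit{arXiv:2611.41149}.

\bibitem{KM}
Koukoulopoulos, D. and J. Maynard. (2020).
On the Duffin--Schaeffer conjecture.
\textit{Ann. of Math.} \textbf{192}, 251-307.

\bibitem{LR}
Lewko, M. and M. Radziwi{\l}{\l}. (2017).
Refinements of G\'{a}l's theorem and applications.
\textit{Adv. Math.} \textbf{305}, 280-297.

\bibitem{MZ}
Mehrdad, B. and L. Zhu. (2013).
Limit theorems for empirical density of greatest common divisors.
\textit{arXiv:1310.7260}.

\bibitem{Sam}
Samorodnitsky, A. (2008).
A modified logarithmic Sobolev inequality for the Hamming cube and some applications.
\textit{arXiv:0807.1679}.

\end{thebibliography}
\end{document}
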